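\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title[Gibbs Dynamics for the Cubic NLS on the Plane]
{Strong Convergence of the Gibbs Dynamics for the Two-Dimensional Cubic Schr\"odinger Equation in the Infinite Volume Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wick-ordered defocusing cubic nonlinear Schr\"odinger equation (NLS) on $\R^2$, with initial data distributed according to an infinite volume $\Phi^4_2$ measure. For every coupling constant, we construct a global flow, defined almost everywhere, which preserves the measure and is unique among statistically translation invariant solutions with these marginals. Bourgain's flows on large tori converge to it in probability whenever the initial data do. This strengthens the weak invariance theorem of Barashkov and Laarne \cite{BL}, and extends the infinite volume limit of Bourgain \cite{B00} to two dimensions. Following an idea of Hong and Yang \cite{HY}, we close an $L^2$ Gr\"onwall argument by a time-averaged bound, uniform in the approximation, where the fixed-time bound is too weak.
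\end{abstract}

\maketitle

\section{Introduction}

The thermal equilibrium of a Hamiltonian field is described by a Gibbs measure. Such a measure is first constructed in a box, and the size of the box is then sent to infinity. Samples of the limiting measure are rough, do not decay, and have arbitrarily large fluctuations far away. For a Schr\"odinger equation, these fluctuations are felt everywhere at once, since high frequencies travel arbitrarily fast. It is therefore a basic question whether the time evolution remains deterministic in this \textit{infinite volume limit}.

We address this question for the defocusing cubic nonlinear Schr\"odinger equation (NLS) in two dimensions,
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\lambda\,\wick{|u|^2u},\qquad (t,x)\in\R\times\R^2,
\end{equation}
where $\lambda>0$ and the colons denote Wick ordering. On the torus $\T^2_L=\R^2/L\Z^2$, its Gibbs measure is the complex $\Phi^4_2$ measure, formally
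$$d\mu_L=Z_L^{-1}\exp\Big\{-\int_{\T^2_L}|\nabla u|^2+|u|^2+\frac\lambda2\,\wick{|u|^4}\ dx\Big\}\,du.$$

The theory in finite volume goes back to Lebowitz, Rose and Speer \cite{LRS} and Bourgain \cite{B94}. On the two-dimensional torus, Bourgain \cite{B96} constructed a global flow for \eqref{NLS} which preserves the Gibbs measure, and Deng, Nahmod and Yue \cite{DNY24} treated all odd powers. On the line, the infinite volume limit was established by Bourgain \cite{B00} up to the cubic power, and by Bringmann and Staffilani \cite{BS} up to the quintic power. See also \cite{KMV} for KdV with white noise data, and \cite{Kl, KWXZ} for recent deterministic results on the one-dimensional cubic NLS without decay. On the plane, invariant Gibbs dynamics are known for wave equations, thanks to finite speed of propagation \cite{BL, OTWZ}. For \eqref{NLS}, the best result we know of is due to Barashkov and Laarne \cite{BL}. By compactness, they obtain a random solution whose law at each time is a limit of the measures $\mu_L$. This leaves open whether the solution is determined by its initial data, whether there is a flow, and whether the periodic solutions converge.

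The purpose of this paper is to answer these three questions affirmatively, for every $\lambda>0$ and every limit of the measures $\mu_L$.

We need a few definitions. Fix a smooth radial $\varphi:\R^2\to[0,1]$ with $\varphi(\xi)=1$ for $|\xi|\le1$ and $\varphi(\xi)=0$ for $|\xi|\ge2$. For dyadic $N\ge2$, let $P_N$ be the Fourier multiplier with symbol $\varphi_N=\varphi(\cdot/N)$, and write $f_N=P_Nf$. We set
$$\cN_N(f):=(|f_N|^2-2\sigma_N)f_N,\qquad \sigma_N:=\frac1{(2\pi)^2}\int_{\R^2}\frac{\varphi_N(\xi)^2}{\la\xi\ra^2}\,d\xi,$$
and define $\wick{|f|^2f}=\cN(f):=\lim_{N\to\infty}\cN_N(f)$ when the limit exists in $\mathcal S'(\R^2)$. Let $X^\alpha$ be the Hilbert space with norm $\|\la x\ra^{-3}\la\nabla\ra^{-\alpha}f\|_{L^2(\R^2)}$. We fix an arbitrary $\alpha\in(0,1)$, put $X=X^\alpha$, and give $C(\R;X)$ the topology of locally uniform convergence. A \textit{solution} is a function $u\in C(\R;X)$ such that $\cN(u(t))$ exists for almost every $t$, $\cN(u)\in L^1_{loc}(\R;X^2)$, and \eqref{NLS} holds in distributions.

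Distributions on a torus are regarded as periodic distributions on $\R^2$. Let $\gamma_L$ be the law of the free field
$$z^L(x)=\frac1L\sum_{k\in\frac{2\pi}L\Z^2}\frac{g_k}{\la k\ra}e^{ik\cdot x},$$
where the $g_k$ are independent standard complex Gaussians with $\E|g_k|^2=1$. With $\sigma_{N,L}=\E|z^L_N(0)|^2$, the precise definition of the Gibbs measure is
\begin{equation}\label{Gibbs}
\begin{aligned}
d\mu_L&=Z_L^{-1}e^{-\cV_L(\T_L^2)}d\gamma_L,\\
\cV_L(S)&=\frac\lambda2\lim_{N\to\infty}\int_S|f_N|^4-4\sigma_{N,L}|f_N|^2+2\sigma_{N,L}^2\ dx,
\end{aligned}
\end{equation}
where the limit is taken in $L^2(\gamma_L)$. For convenience, $L\ge8$ is an even integer. We denote Bourgain's flow on $\T_L^2$ by $\Phi^L$.

\begin{thm}[Infinite volume limit]\label{main theorem}
Let $\lambda>0$. The measures $\mu_L$ are tight on $X$. Let $\mu$ be the weak limit of $\mu_{L_n}$ along any sequence $L_n\to\infty$ for which the limit exists. Then there is a Borel map $\Phi:X\to C(\R;X)$, $f\mapsto(\Phi_t(f))_{t\in\R}$, with the following properties.
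\begin{enumerate}[(i)]
\item (Global flow) For $\mu$-almost every $f$, $\Phi(f)$ is a solution to \eqref{NLS} with initial data $f$. For all $t,s\in\R$, we have $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere, and $\Phi_t$ commutes almost everywhere with each spatial translation.
\item (Invariance) Each $\Phi_t$ preserves $\mu$.
\item (Uniqueness) Let $u$ be a random solution whose law is invariant under spatial translations. If $u(t)$ has law $\mu$ for every $t$, then $u=\Phi(u(0))$ almost surely.
\item (Strong convergence) Let $f^n$ and $f$ be random data on a common probability space, with laws $\mu_{L_n}$ and $\mu$. If $f^n\to f$ in $X$ in probability, then for every $T>0$,
$$\sup_{|t|\le T}\|\Phi^{L_n}_t(f^n)-\Phi_t(f)\|_X\to0\quad\textup{in probability}.$$
Moreover, there is a coupling of the data for which this convergence holds almost surely.
\end{enumerate}
\end{thm}

\begin{rem}
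\begin{enumerate}[(i)]
\item No smallness of $\lambda$, decay of correlations, or uniqueness of the limiting measure is assumed. The sequence $L_n$ serves only to select $\mu$, and the solutions converge without passing to a further subsequence.
\item Uniqueness is meant in the statistical class in $(iii)$. We do not prove uniqueness of individual solutions in a deterministic function space, or a rate of convergence in $L$.
\end{enumerate}
\end{rem}

The main tool is a stability estimate whose constants do not depend on the volume. Let $\T^2=\T^2_{2\pi}$, let $z=z^{2\pi}$ be the free field on this fixed torus, let $\gamma$ be its law, and put $Q=(-\frac12,\frac12)^2$. A family of random distributions is \textit{homogeneous} if its joint law is invariant under spatial translations. A homogeneous random element $f$ of $X$ is \textit{locally Gaussian}, with constants $C_0\geq1$ and $1<r<\infty$, if
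\begin{equation}\label{LG}
\E F(f)\le C_0\|F\|_{L^r(\gamma)}
\end{equation}
for every measurable $F\ge0$ that depends only on the restriction to $Q$. A random solution $u$ is \textit{admissible} if it is homogeneous and each $u(t)$ is locally Gaussian, with constants independent of $t$.

\begin{thm}[Uniform stability estimate]\label{stability}
Let $u$ and $v$ be admissible solutions such that the pair $(u,v)$ is homogeneous, and set
$$d_N(t):=\big(\E|u_N(t,0)-v_N(t,0)|^2\big)^{1/2}.$$
There are $C_1,N_0\geq1$, depending only on $\lambda$, $C_0$ and $r$, such that for $N\ge N_0$ and $|t-s|\le1$,
$$d_N(t)\le C_1e^{C_1|t-s|\log N\log\log N}\big(d_N(s)+N^{-\frac1{20}}\big).$$
\end{thm}

Our strategy comes from the work of Hong and Yang \cite{HY} on continuum limits of discrete NLS. They improved the weak convergence in \cite{KLS} to strong convergence by observing that Gr\"onwall's inequality in $L^2$ needs only a time-averaged bound on the potential. Dispersion provides such a bound, uniformly in the approximation parameter, even when no adequate bound holds at fixed times.

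In our setting, the potential is essentially $u_N^2$. If only events of probability $N^{-c}$ may be discarded, its size at a fixed time is $(\log N)^2$. The resulting factor $e^{t(\log N)^2}$ overwhelms the truncation error, which is a negative power of $N$ (Proposition \ref{consistency}). We therefore average the contribution of each frequency $M$ over a time slightly shorter than $1/M$. During this time, the waves stay in a unit square, where they are close to free waves with nearly Gaussian data. After averaging, only low frequencies and small momentum transfers survive (Proposition \ref{averaged}), and they contribute $\log N\log\log N$. Along $N=2^{2^j}$, Theorem \ref{stability} is thus effective for a time of order $1/j$. Uniqueness for all times follows because $\sum1/j=\infty$.

\begin{rem}
Several other ideas are borrowed. The logarithmic Gr\"onwall argument goes back to Yudovich \cite{Y}, and its iteration over decreasing frequency cut-offs to Bourgain \cite{B00} (see also \cite{BS}). The time scale $1/M$ is that of Burq, G\'erard and Tzvetkov \cite{BGT}. Homogeneous random solutions are classical in fluid mechanics \cite{VF}. Lemma \ref{tensor} is a case of the random tensor estimate of Deng, Nahmod and Yue \cite{DNY22}, and its proof by the matrix Khintchine inequality is also known \cite{Ka}. The passage from uniqueness to a flow and to convergence in probability follows Yamada and Watanabe \cite{YW} and Gy\"ongy and Krylov \cite{GK}.
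\end{rem}

\subsection{Organization of the paper}
Section 2 collects tools for homogeneous and Gaussian fields. In Section 3, we show that the Gibbs measures are locally Gaussian, uniformly in $L$. In Section 4, we compare admissible solutions with free waves and estimate the truncation error. Section 5 contains the time-averaged bound and the proof of Theorem \ref{stability}. Theorem \ref{main theorem} is proved in Section 6.

\subsection{Notations}
Constants in $\ls$, $\sim$ and $O(\cdot)$ may depend on $\lambda,\alpha,C_0,r$ and the fixed cut-offs. They do not depend on $L$, on frequencies, or on the exponent $q$ unless indicated. The letters $N,M,K$ denote dyadic numbers $\geq2$. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, where $\Omega$ is the probability space. For a homogeneous random function $F$, the quantities $\E F(x)$ and $\|F(x)\|_q$ do not depend on $x$, and we omit $x$. Finally, $B=\{|x|\le\frac14\}$ and $\|\psi\|_*=\sum_{j\in\Z^2}\|\psi\|_{L^2(j+Q)}$.

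\section{Preliminaries}

\subsection{Homogeneous fields}
By a \textit{field} we mean a smooth random function with finite moments of all orders, whose Fourier transform is supported in a deterministic compact set. On fields, every smooth Fourier multiplier acts as convolution with a Schwartz function. If $(F,G)$ is a homogeneous pair of fields, then by Minkowski's inequality and Fubini's theorem,
\begin{equation}\label{homogeneous}
\|k*F\|_q\le\|k\|_{L^1}\|F\|_q,\qquad \E[F\,m(D)G]=\E[G\,m(-D)F].
\end{equation}
By Bochner's theorem, $\|m(D)F\|_2^2=\int|m|^2dS$ for a positive measure $S$ carried by the frequency support of $F$. In particular, $e^{it\Delta}$ preserves $\|F\|_2$.

Let $k_{M,t}$ be the convolution kernel of $e^{it\Delta}P_M$, and let $k_M=k_{M,0}$. Then
\begin{equation}\label{kernel}
|k_{M,t}(x)|\ls M^2\la Mx\ra^{-100}\ \textup{ if }|x|\ge8|t|M,\qquad \|k_{M,t}\|_{L^1}\ls1+|t|M^2.
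\end{equation}
The first bound is non-stationary phase. The second follows from the first, the Cauchy--Schwarz inequality, and $\|k_{M,t}\|_{L^2}\ls M$.

\subsection{Gaussian estimates}
We use the hypercontractive inequality $\|F\|_q\le q^{n/2}\|F\|_2$, valid for $q\ge2$ and polynomials $F$ of degree at most $n$ in Gaussian variables \cite{S}. Set $\kappa_N=\E|z_N|^2-\sigma_N$. The inverse Fourier transform of $(\varphi_{2N}^2-\varphi_N^2)\la\xi\ra^{-2}$ is $O(\la Nx\ra^{-10})$, so Poisson summation gives
\begin{equation}\label{kappa}
|\kappa_N|\ls1,\qquad|\kappa_M-\kappa_N|\ls N^{-10}\quad(M\ge N).
\end{equation}
With $k=k_1-k_2+k_3$, we have the chaos expansion
\begin{equation}\label{chaos}
\cN_N(z)=2\kappa_Nz_N+\frac1{(2\pi)^3}\sum_{k_1,k_2,k_3\in\Z^2}\Big(\prod_{j=1}^3\frac{\varphi_N(k_j)}{\la k_j\ra}\Big)\,\wick{g_{k_1}\bar g_{k_2}g_{k_3}}\,e^{ik\cdot x}.
\end{equation}
Recall also that $\|\sum c_{k_1k_2k_3}\wick{g_{k_1}\bar g_{k_2}g_{k_3}}\|_2^2\le2\sum|c_{k_1k_2k_3}|^2$.

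Time averages produce the function $\vartheta(y)=\int_0^1e^{2isy}ds$, which obeys $|\vartheta(y)|\ls\la y\ra^{-1}$. The only counting estimate we need is
\begin{equation}\label{counting}
\frac1{H^2}\sum_{k\in\Z^2,\ |k|\le2H}\la\tau(a\cdot k-c)\ra^{-2}\ls\frac1H+\frac1{\tau H|a|}
\end{equation}
for $H\ge1$, $\tau>0$, $a\ne0$ and $c\in\R$. To prove it, sum first in the coordinate direction in which $a$ has its larger component.

\begin{lem}[Random matrix estimate]\label{tensor}
Let $h=(h_{\xi_1\xi_2\eta_1\eta_2})$ be a complex array in which each index takes at most $D$ values, and let $\mathcal A$ be the matrix with entries $\mathcal A_{\eta_1\eta_2}=\sum_{\xi_1,\xi_2}h_{\xi_1\xi_2\eta_1\eta_2}g_{\xi_1}g_{\xi_2}$. Let $[h]$ be the largest operator norm of the four matrices obtained by splitting the indices of $h$ into rows and columns as
$$(\xi_1\xi_2\eta_1\,|\,\eta_2),\quad(\xi_1\eta_1\,|\,\xi_2\eta_2),\quad(\eta_1\,|\,\xi_1\xi_2\eta_2),\quad(\xi_2\eta_1\,|\,\xi_1\eta_2).$$
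Then $\big\|\|\mathcal A\|_{op}\big\|_q\ls(q+\log D)[h]$ for $q\ge2$.
\end{lem}

\begin{proof}
Write $\mathcal A=\mathcal A(g,g)$ as a bilinear expression, and let $g'$ be an independent copy of $g$. The vectors $g^\pm=(g\pm g')/\sqrt2$ are independent standard Gaussians. Since $\E[g'_{\xi_1}g'_{\xi_2}]=0$ for all $\xi_1,\xi_2$, we have $\mathcal A(g,g)=2\E[\mathcal A(g^+,g^-)\,|\,g]$. By Jensen's inequality, it suffices to estimate $\mathcal A(g^+,g^-)$. The matrix Khintchine inequality \cite{LP, T} states that, for deterministic matrices $A_j$ with at most $D^2$ rows and columns,
$$\Big\|\big\|\textstyle\sum_jg_jA_j\big\|_{op}\Big\|_q\ls\sqrt{q+\log D}\,\max\Big\{\big\|\sum_jA_jA_j^*\big\|_{op},\big\|\sum_jA_j^*A_j\big\|_{op}\Big\}^{1/2}.$$
The last factor is the larger of the norms of the block row and the block column formed by the $A_j$. We apply this inequality in $g^+$, and then in $g^-$ to each of the two block matrices.
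\end{proof}

\section{Uniform Local Bounds for the Gibbs Measures}

Besides invariance in finite volume, the following proposition is the only information about the Gibbs measures that we use.

\begin{prop}[Uniform local Gaussian bound]\label{local}
The measures $\mu_L$ and their weak limits on $X$ satisfy \eqref{LG}, with $C_0$ and $r$ depending only on $\lambda$.
\end{prop}

Bounds of this type are classical in constructive field theory \cite{GRS, FS}. We include a proof in the form we need. For $j\in\Z^2/L\Z^2$, let
$$\theta_j(x)=\big(j_1+(-1)^{j_1}x_1,\ j_2+(-1)^{j_2}x_2\big).$$
If $F$ depends only on the restriction to $Q$, we put $F_j(f)=F(f\circ\theta_j)$. This is the copy of $F$ obtained by reflecting $Q$ successively onto $j+Q$. We recall three standard facts.
\begin{enumerate}[(a)]
\item \textit{Locality} \cite{S, GJ}. Up to null sets, $\cV:=\cV_L(Q)$ depends only on the restriction to $Q$, and $\cV_L(\T_L^2)=\sum_j\cV_j$.
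\item \textit{Nelson's estimate} \cite{S, GJ, OT}. For every $s>0$, the expectation of $\exp\{-s\int_Q(\wick{|z|^4}+a\,\wick{|z|^2})dx\}$ is finite, and is bounded for $a$ in bounded subsets of $\R$.
\item \textit{Chessboard estimate} \cite{FS, FILS}. If a probability measure $\nu$ is reflection positive with respect to all the lines $x_i\in\frac12+\Z$ of $\T_L^2$, then $\int Fd\nu\le(\int\prod_jF_j\,d\nu)^{1/L^2}$ for bounded $F\ge0$ as above.
\end{enumerate}
The measure $\gamma_L$ is reflection positive \cite{GJ}. Indeed, take the reflection in $x_1=0$. For each transverse frequency $k_2$, the reflected covariance on $0<x_1,y_1<\frac L2$ is a positive multiple of $\cosh(\la k_2\ra(\frac L2-x_1-y_1))$, which is a positive semidefinite kernel. By (a), $\mu_L$ is reflection positive as well.

\begin{lem}\label{product}
There are absolute constants $C$ and $r_1$ such that every measurable $F\ge0$ depending only on the restriction to $Q$ satisfies
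$$\int\prod_jF_j\,d\gamma_L\le\big(C\|F\|_{L^{r_1}(\gamma)}\big)^{L^2}.$$
Moreover, the restrictions of $z^L$ and $z$ to $Q$ have equivalent laws.
\end{lem}

\begin{proof}
Apply H\"older's inequality to the four parity classes of $j$. By the symmetries of $\gamma_L$, the integral is at most $\int\prod_{j\,\mathrm{even}}F_j^4\,d\gamma_L$, where both coordinates of $j$ are even. For such $j$, the squares $j+2Q$ are disjoint. Splitting off the subspaces $H_0^1(j+2Q)$ from $H^1(\T_L^2)$, we obtain the Markov decomposition
$$z^L=\sum_{j\,\mathrm{even}}\zeta_j+\eta.$$
The summands are independent, each $\zeta_j$ is a translated copy of the Dirichlet free field $\zeta$ on $2Q$, and $(1-\Delta)\eta=0$ in each $j+2Q$.

By the Cameron--Martin formula and H\"older's inequality,
\begin{equation}\label{CM}
\E G(\zeta+h)\le e^{\|h\|_{H^1}^2/(s-1)}\|G(\zeta)\|_s\qquad(G\ge0,\ h\in H^1_0(2Q),\ s>1).
\end{equation}
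Fix $\omega\in C_c^\infty(2Q)$ equal to one on $Q$, and let $\omega_j=\omega(\cdot-j)$. Interior elliptic regularity gives $\sum_{j\,\mathrm{even}}\|\omega_j\eta\|_{H^1}^2\le C_2\|\eta\|_{H^{-1}(\T^2_L)}^2$ with an absolute constant $C_2$. We condition on $\eta$ and use \eqref{CM} with $s=1+2C_2$ in each square, to get
$$\int\prod_{j\,\mathrm{even}}F_j^4\,d\gamma_L\le\|F(\zeta)\|_{4s}^{L^2}\ \E e^{\frac12\|\eta\|_{H^{-1}}^2}.$$
Since $\eta=\E[z^L|\eta]$, Jensen's inequality bounds the last expectation by
$$\E e^{\frac12\|z^L\|^2_{H^{-1}}}=\prod_{k\in\frac{2\pi}L\Z^2}\big(1-\tfrac12\la k\ra^{-4}\big)^{-1}\le e^{CL^2}.$$

It remains to replace $\zeta$ by $z$. On $\T^2$, we decompose $z=\zeta+\eta'$ in the same way, using the single square $2Q$. Applying \eqref{CM} to $G(\cdot+h)$ with shift $-h$ and $s=2$, we find $(\E G(\zeta))^2e^{-2\|h\|_{H^1}^2}\le\E G(\zeta+h)^2$. We take $G=F^{4s}$ and average over $h=\omega\eta'$. This gives $\|F(\zeta)\|_{4s}\ls\|F(z)\|_{8s}$. Finally, by the Cameron--Martin theorem, the laws of $z^L$ and $z$ on $Q$ are both equivalent to that of $\zeta$.
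\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
The interaction has mean zero under $\gamma_L$, so $Z_L\ge1$. Hence (c), (a) and Lemma \ref{product} give, for bounded $F\geq0$,
$$\int Fd\mu_L\le\Big(\int\prod_j(Fe^{-\cV})_j\,d\gamma_L\Big)^{1/L^2}\le C\|F\|_{L^{2r_1}(\gamma)}\|e^{-\cV}\|_{L^{2r_1}(\gamma)}.$$
As in \eqref{kappa}, $\sigma_{N,L}-\E|z_N|^2$ converges as $N\to\infty$, to a limit that is bounded uniformly in $L$. Thus, under $\gamma$, we have $\cV=\frac\lambda2\int_Q(\wick{|z|^4}+a_L\wick{|z|^2}+b_L)dx$ with bounded $a_L$ and $b_L$. Now (b) yields \eqref{LG} with $r=2r_1$. The inequality passes to weak limits when $F$ is a bounded continuous function of finitely many pairings with elements of $C_c^\infty(Q)$. It extends to all measurable $F\geq0$ by approximation.
\end{proof}

\section{Some Properties of Admissible Solutions}

We first show that a locally Gaussian distribution may be replaced, near a given point and for a short time, by a nearly Gaussian distribution on the fixed torus $\T^2$.

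\begin{lem}[Local model]\label{model}
Let $f$ be locally Gaussian. After enlarging the probability space, there is a random distribution $\phi$ on $\T^2$ such that, for $q\ge2$ and all measurable $F$,
\begin{equation}\label{transfer}
\|F(\phi)\|_q\ls\|F(z)\|_{rq},
\end{equation}
and
\begin{equation}\label{model error}
\sup_{x\in B}\|e^{it\Delta}P_M(f-\phi)(x)\|_q\ls\sqrt q\,M^{-50}\qquad\textup{if }|t|\le\tfrac1{64M}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{LG} and duality, the law of $f|_Q$ has a density $\varrho$ with respect to that of $z|_Q$, and $\|\varrho\|_{L^{r'}(\gamma)}\le C_0$. The measure $\varrho\,d\gamma$ and the law of $f$ have the same restriction to $Q$. Using regular conditional distributions, we can therefore construct $\phi$ with law $\varrho\,d\gamma$ such that $\phi=f$ on $Q$. H\"older's inequality gives \eqref{transfer}.

If $\psi$ is supported in a translate of $Q$, then $\|\la z,\psi\ra\|_q\ls\sqrt q\|\psi\|_{L^2}$. By \eqref{LG}, homogeneity, \eqref{transfer} and a partition of unity, it follows that
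$$\|\la f,\psi\ra\|_q+\|\la\phi,\psi\ra\|_q\ls\sqrt q\,\|\psi\|_*\qquad(\psi\in\mathcal S).$$
We apply this to $\psi=(1-\tilde\chi)k_{M,t}(x-\cdot)$, where $\tilde\chi\in C_c^\infty(Q)$ equals one on $\{|y|\le\frac38\}$. By \eqref{kernel}, $\|\psi\|_*\ls M^{-50}$, and \eqref{model error} follows.
\end{proof}

\begin{lem}[Fixed-time bounds]\label{fixed time}
Let $f$ be locally Gaussian. Then $\cN_N(f)$ converges in $X^2$, almost surely and in mean square. For $q\ge2$ and $\psi\in\mathcal S$, we have
\begin{align}
\|f_N\|_q&\ls(q\log N)^{1/2},\label{F1}\\
\|\la\cN(f)-\cN_N(f),\psi\ra\|_q&\ls q^{3/2}N^{-1}\log N\,\|\psi\|_*,\label{F2}\\
\|\cN_N(f)\|_q+\|P_N\cN(f)\|_q&\ls(q\log N)^{3/2},\label{F3}\\
\big\||k_K|*|f_N|^2\big\|_q&\ls\log N+q\log K\qquad\textup{if }K\ge\log N.\label{F4}
\end{align}
\end{lem}

\begin{proof}
The bound \eqref{F1} holds for $z$, and hence for $f$ by Lemma \ref{model}.

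Next, let $\psi\in L^2$ be supported in $B$. In the expansion \eqref{chaos} of $\cN_{2N}(z)-\cN_N(z)$, the cubic terms have $N\le\max_j|k_j|\le4N$. For fixed $k$, the sum of $\prod_j\la k_j\ra^{-2}$ over these terms is $O(N^{-2}(\log N)^2)$, because the largest frequency is determined by the other two. The linear terms have coefficients $O(N^{-1})$ by \eqref{kappa}. Hypercontractivity and Lemma \ref{model} now give
$$\|\la\cN_{2N}(f)-\cN_N(f),\psi\ra\|_q\ls q^{3/2}N^{-1}\log N\,\|\psi\|_*.$$
By homogeneity and a partition of unity, this holds whenever $\|\psi\|_*<\infty$. Taking translates of the kernel of $\la\nabla\ra^{-2}$ for $\psi$, we obtain convergence in $X^2$. Summation in $N$ gives \eqref{F2}. Since $\|k_N\|_*\ls N$ and $\sigma_N\ls\log N$, \eqref{F3} follows from \eqref{F1} and \eqref{F2}.

In \eqref{F4}, the part of $k_K$ outside $B$ contributes $O(K^{-50}q\log N)=O(q)$. For the other part, Lemma \ref{model} reduces the matter to $\int_B|k_K||z_N|^2dx$. This variable has mean $O(\log N)$. The covariance of $z_N$ on $B\times B$ is $O(|\log|x-y||)$ uniformly in $N$, so its variance is at most
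$$C\int_B\int_B|k_K(x)||k_K(y)|\,(\log|x-y|)^2\,dxdy\ls(\log K)^2.$$
Hypercontractivity, applied to the centered variable, completes the proof.
\end{proof}

Let $u$ be an admissible solution. Then $\partial_tu_M=i\Delta u_M-i\lambda P_M\cN(u)$. Duhamel's formula, together with $P_M=P_{2M}P_M$, \eqref{homogeneous}, \eqref{kernel} and \eqref{F3}, yields
\begin{equation}\label{short time}
\|u_M(s+t)-e^{it\Delta}u_M(s)\|_q\ls|t|(1+|t|M^2)(q\log M)^{3/2}.
\end{equation}
Moreover,
\begin{equation}\label{truncated}
i\partial_tu_N+\Delta u_N=\lambda\cN_N(u)+\lambda\cR_N(u),\qquad\cR_N:=P_N\cN-\cN_N.
\end{equation}
At a fixed time, \eqref{F3} gives no smallness for the error $\cR_N(u)$. We gain a power of $N$ by integrating in time.

\begin{prop}[Truncation error]\label{consistency}
If $u$ is admissible, $N$ is large and $0\le t\le1$, then
$$\Big\|\int_0^te^{i(t-s)\Delta}\cR_N(u(s))\,ds\Big\|_2\ls N^{-\frac1{10}}.$$
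\end{prop}

\begin{proof}
Put $\Lambda=\log N$ and $\tau=N^{-3/2}$, and choose $M\sim N^{5/4}$. By \eqref{F2}, we may replace $\cR_N$ by $\cR':=P_N\cN_M-\cN_N$ at the cost of $O(\Lambda N^{-1/4})$. We divide $[0,t]$ into intervals $[s,s+\tau]$ and one shorter interval. The latter contributes $O(\tau\Lambda^{3/2})$ by \eqref{F3}. For $0\le t'\le\tau$, \eqref{F1} and \eqref{short time} with $q=6$ give
$$\|\cR'(u(s+t'))-\cR'(e^{it'\Delta}u(s))\|_2\ls\Lambda^{5/2}\tau^2M^2\ls\Lambda^{5/2}N^{-1/2}.$$
Since the free flow preserves $\|\cdot\|_2$, it suffices to show that $\|Y(f)\|_2\ls N^{-1/10}$ for $f=u(s)$, where
$$Y(f):=\frac1\tau\int_0^\tau\Big(k_{N,-t}*\cN_M(e^{it\Delta}f)-k_{8N,-t}*\cN_N(e^{it\Delta}f)\Big)(0)\,dt.$$

Let $\phi$ be given by Lemma \ref{model}. The two kernels have $L^1$ norm $O(N^{1/2})$ on $B$ and $O(N^{-50})$ outside $B$. At every point, the truncated free waves with data $f$ or $\phi$ are $O(M^2)$ in $L^6(\Omega)$. Hence \eqref{model error} gives $\|Y(f)-Y(\phi)\|_2\ls N^{-10}$. By \eqref{transfer} and hypercontractivity, it remains to estimate $\|Y(z)\|_2$.

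The linear part of $Y(z)$ is $2(\kappa_M-\kappa_N)z_N(0)$, which is negligible by \eqref{kappa}. For the cubic part, put $a=k_1-k_2$ and $b=k_3-k_2$, so that $|k|^2-|k_1|^2+|k_2|^2-|k_3|^2=2a\cdot b$. Its variance is bounded by a constant times
$$\sum_{k_1,k_2,k_3}\frac{m^2\,\la\tau a\cdot b\ra^{-2}}{\la k_1\ra^2\la k_2\ra^2\la k_3\ra^2},\qquad m=\varphi_N(k)\prod_{j=1}^3\varphi_M(k_j)-\prod_{j=1}^3\varphi_N(k_j).$$
Here $|m|\le1$, and $m=0$ unless $N/3\le\max_j|k_j|\le2M$. We distinguish two cases.

Suppose that $\min(|a|,|b|)\le N^{3/4}$. By symmetry, we may assume that $|a|\le N^{3/4}$. If $|k_2|\ge N/4$, then $|k_1|\sim|k_2|$, and summing in $a$, $k_2$ and $k_3$ gives $O(N^{3/2}N^{-2}\Lambda)$. If $|k_2|<N/4$, then
$$|m|=\varphi_M(k_3)\,|\varphi_N(k_3+a)-\varphi_N(k_3)|\ls N^{-1/4},$$
and the sum is $O(\Lambda^3N^{-1/2})$.

Suppose now that $|a|,|b|>N^{3/4}$. If $|k_1|\ge N/10$, we fix $k_2$ and $k_3$, hence $b$, and sum in $k_1$ over dyadic annuli by \eqref{counting}. The total is $O(\Lambda^2(\tau N^{7/4})^{-1})=O(\Lambda^2N^{-1/4})$. The terms with $|k_3|\ge N/10$ are symmetric. In the remaining terms $|k_2|\ge N/3$ and $|k_1|,|k_3|<N/10$, so $a\cdot b\gtrsim N^2$ and the sum is $O(\Lambda^3N^{-1})$.

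Altogether $\|Y(z)\|_2\ls\Lambda^{3/2}N^{-1/8}\ls N^{-1/10}$.
\end{proof}

\section{A Time-Averaged Bound (Proof of Theorem \ref{stability})}

Throughout this section $N$ is large, and we set
$$\Lambda=\log N,\qquad A\in2^{\mathbb N}\cap[\Lambda^3,2\Lambda^3),\qquad K=A^4,\qquad\frac1p=\frac12-\frac2\Lambda.$$
The space $L^\Lambda(\Omega)$ will play the role of $L^\infty$. Indeed, $\|F\|_p\le\|F\|_2^{1-8/\Lambda}\|F\|_4^{8/\Lambda}$ and $N^{1/\Lambda}=e$, so
\begin{equation}\label{interpolation}
\|F\|_p\ls\|F\|_2+N^{-1}\qquad\textup{whenever }\|F\|_4\le N^{10}.
\end{equation}
With $\Pi=P_K^2$, we remove the small momentum transfers from a product of four functions by defining
$$T(f_1,f_2,w_1,w_2):=f_1f_2\bar w_1\bar w_2-\Pi(f_1\bar w_1)\,f_2\bar w_2-\Pi(f_1\bar w_2)\,f_2\bar w_1.$$
This expression is symmetric in $(w_1,w_2)$. For a homogeneous family of fields, \eqref{homogeneous} shows that $\E T$ is also symmetric in $(f_1,f_2)$, and that
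\begin{equation}\label{Holder}
|\E T(f_1,f_2,w_1,w_2)|\ls\|f_1\|_\Lambda\|f_2\|_\Lambda\|w_1\|_p\|w_2\|_2.
\end{equation}

\begin{prop}[Frequency localized time-averaged bound]\label{averaged}
Let $u$ be admissible. Let $y^0$ be a field with frequencies $|\xi|\le2N$ and $\|y^0\|_4\le N$, such that $(u,y^0)$ is homogeneous. For $K^2<M\le N$, put
$$f_1=u_M-u_{M/2},\quad f_2=u_M+u_{M/2},\quad y(t)=e^{it\Delta}y^0,\quad\tau_M=\frac1{A^2M}.$$
Then
$$\Big|\frac1{\tau_M}\int_0^{\tau_M}\E T(f_1,f_2,y,y)(t)\,dt\Big|\ls\frac1\Lambda\big(\|y^0\|_2+N^{-1}\big)^2.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{stability}, assuming Proposition \ref{averaged}]
Admissibility is preserved by time translations and by $u(t)\mapsto\bar u(-t)$. Thus we may take $s=0\le t\le1$. Let $w=u_N-v_N$ and $\varepsilon=N^{-1/20}$. A direct expansion gives
$$\cN_N(u)-\cN_N(v)=V_1w+V_2\bar w,$$
where
$$V_1=|u_N|^2+|v_N|^2-\tfrac12|w|^2-2\sigma_N,\qquad V_2=\tfrac12(u_N^2+v_N^2).$$
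Note that $V_1$ is real and that $V_2$ contains no product of $u$ with $v$.

Define
$$W(t)=w(t)+i\lambda\int_0^te^{i(t-s)\Delta}\big(\cR_N(u)-\cR_N(v)\big)(s)\,ds$$
and $\delta(t)=(\|W(t)\|_2^2+\varepsilon^2)^{1/2}$. By \eqref{truncated} and Proposition \ref{consistency},
$$i\partial_tW+\Delta W=\lambda(V_1w+V_2\bar w),\qquad W(0)=w(0),\qquad\|W-w\|_2\ls\varepsilon^2.$$
It follows from \eqref{F1} and \eqref{interpolation} that $\|w\|_p\ls\delta$ and $\|V_1w+V_2\bar w\|_2\ls\Lambda^2\delta$. Since $\E[\bar W\Delta W]$ is real, we get $|\delta'|\ls\Lambda^2\delta$. Therefore, for $s,s'\in[0,1]$ with $|s'-s|\le\Lambda^{-2}$,
\begin{equation}\label{w free}
\delta(s')\sim\delta(s),\qquad\|w(s')-e^{i(s'-s)\Delta}w(s)\|_2\ls\big(\Lambda^2|s'-s|+\varepsilon\big)\delta(s).
\end{equation}
Since $V_1$ is real, we also have the more precise identity
\begin{equation}\label{mass identity}
\frac d{dt}\delta^2=\lambda\,\mathrm{Im}\,\E\big[(u_N^2+v_N^2)\bar w^2\big]+O(\Lambda^2\varepsilon\delta^2).
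\end{equation}

We treat the term with $u$; the term with $v$ is identical. By symmetry and telescoping,
\begin{align*}
\E[u_N^2\bar w^2]&=2\,\E\big[(P_K(u_N\bar w))^2\big]+\E T(u_{K^2},u_{K^2},w,w)\\
&\quad+\sum_{K^2<M\le N}\E T(u_M-u_{M/2},u_M+u_{M/2},w,w)\\
&=:I+II+\sum_{K^2<M\le N}III_M.
\end{align*}
For $I$, the Cauchy--Schwarz inequality in the convolution and \eqref{F4} give
$$|I|\le2\,\E\big[(|k_K|*|u_N|^2)(|k_K|*|w|^2)\big]\ls\big\||k_K|*|u_N|^2\big\|_{\Lambda/4}\|w\|_p^2\ls\Lambda\log\Lambda\ \delta^2.$$
For $II$, \eqref{Holder} and \eqref{F1} give $|II|\ls\Lambda\log(K^2)\,\delta^2\ls\Lambda\log\Lambda\ \delta^2$.

For $III_M$, we divide $[0,t]$ into intervals $[s,s+\tau_M]$ and a final shorter interval. On each full interval, we replace $w$ by the free wave with data $w(s)$ at time $s$. By \eqref{kernel}, \eqref{interpolation}, \eqref{Holder} and \eqref{w free}, this changes $III_M$ by at most
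$$C\Lambda^2(\Lambda^2\tau_M+\varepsilon)\delta(s)^2\ls\Lambda^{-1}\delta(s)^2.$$
We then apply Proposition \ref{averaged} to $u(s+\cdot)$. On the final interval, we use \eqref{Holder}. This yields
$$\Big|\int_0^tIII_M\,ds\Big|\ls\frac1\Lambda\int_0^t\delta(s)^2ds+\tau_M\Lambda^2\delta(t)^2.$$
There are $O(\Lambda)$ values of $M$, and $\Lambda^2\sum_M\tau_M\to0$ as $N\to\infty$. Thus, integrating \eqref{mass identity} and absorbing the last term, we obtain
$$\delta(t)^2\le2\delta(0)^2+C\Lambda\log\Lambda\int_0^t\delta(s)^2ds.$$
Since $d_N(t)\ls\delta(t)$ and $\delta(0)\le d_N(0)+\varepsilon$, Gr\"onwall's inequality proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{averaged}]
Write $\tau=\tau_M$ and $\delta=\|y^0\|_2+N^{-1}$. We call an error \textit{acceptable} if it is $O(\Lambda^2A^{-1}\delta^2)$, and hence $O(\Lambda^{-1}\delta^2)$. By \eqref{F1}, \eqref{kernel} and \eqref{interpolation}, we have $\|f_j\|_\Lambda\ls\Lambda$ and $\|y\|_p\ls\delta$ on $[0,\tau]$.

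\smallskip
\noindent\textit{Step 1. High frequencies of $y$.}
Let $y^l=P_{AM}y$, $y^h=y-y^l$ and $\tilde y=y+y^l$. Then $\Pi(f_j\overline{y^h})=0$ for $j=1,2$, because $AM-2M>2K$. With $V=f_1f_2$, we thus have
$$\E T(f_1,f_2,y,y)-\E T(f_1,f_2,y^l,y^l)=\E T(f_1,f_2,\tilde y,y^h)=\E\big[V\,\overline{\tilde y\,y^h}\big].$$
This term is non-resonant. Put $\zeta=\Delta^{-1}y^h$. Since $\tilde y$ and $\zeta$ are free waves, \eqref{homogeneous} gives
$$\frac d{dt}\E\big[V\,\overline{\tilde y\,\zeta}\big]=-2i\,\E\big[V\,\overline{\tilde y\,y^h}\big]+\E\Big[\overline{\tilde y}\,\big((\partial_tV-i\Delta V)\bar\zeta-2i\nabla V\cdot\nabla\bar\zeta\big)\Big].$$
We have $\|\zeta\|_2\le(AM)^{-2}\delta$ and $\|\nabla\zeta\|_2\le(AM)^{-1}\delta$. By \eqref{F1}, \eqref{F3} and the equation,
$$\|\nabla^nV\|_{\Lambda/2}\ls M^n\Lambda^2\quad(n=0,1,2),\qquad\|\partial_tV\|_{\Lambda/2}\ls\Lambda(M^2\Lambda+\Lambda^3)\ls M^2\Lambda^2.$$
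Integrating the identity in time, we find
$$\Big|\frac1\tau\int_0^\tau\E\big[V\,\overline{\tilde y\,y^h}\big]dt\Big|\ls\Lambda^2\Big(\frac1{\tau A^2M^2}+\frac1A\Big)\delta^2=\Lambda^2\Big(\frac1M+\frac1A\Big)\delta^2,$$
which is acceptable.

\smallskip
\noindent\textit{Step 2. Reduction to free waves on $\T^2$.}
Fix a real smooth $\chi$, supported in $B$, with $\int\chi^2=1$. We identify functions supported in $B$ with their periodizations, and write $\mathcal T=\int_{\T^2}T\,dx$. In the expression $\mathcal T(f_1,f_2,\chi y^l,\chi y^l)$, only the values of $f_j$ on $B$ occur. By homogeneity,
\begin{align*}
\E T(f_1,f_2,y^l,y^l)&=\E\int_{\R^2}\chi^2\,T(f_1,f_2,y^l,y^l)\,dx\\
&=\E\mathcal T(f_1,f_2,\chi y^l,\chi y^l)+O(K^{-1}\Lambda^2\delta^2).
\end{align*}
Indeed, let $\pi_K$ be the kernel of $\Pi$. Moving one factor $\chi$ through $\Pi$ costs $\int|x||\pi_K(x)|dx\ls K^{-1}$, and periodization changes $\pi_K$ by $O(K^{-1})$ on $B-B$.

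For periodic random functions, which need not be homogeneous, H\"older's inequality in $\Omega$ and Young's inequality in $x$ give
\begin{equation}\label{Holder torus}
|\E\mathcal T(F_1,F_2,w_1,w_2)|\ls\|F_1\|_{L^\infty_xL^\Lambda_\Omega}\|F_2\|_{L^\infty_xL^\Lambda_\Omega}\|w_1\|_{L^2_xL^p_\Omega}\|w_2\|_{L^2_xL^2_\Omega}.
\end{equation}
Let $\phi$ be the model for $u(0)$ from Lemma \ref{model}, and set
$$F_1=e^{it\Delta}(\phi_M-\phi_{M/2}),\qquad F_2=e^{it\Delta}(\phi_M+\phi_{M/2}).$$
By \eqref{transfer}, $\|F_j(t,x)\|_\Lambda\ls\Lambda$ for all $x$. For $x\in B$ and $0\le t\le\tau$, \eqref{model error} and \eqref{short time} give
$$\|f_j(t,x)-F_j(t,x)\|_\Lambda\ls\tau^2M^2\Lambda^3+\Lambda^{1/2}M^{-50}\ls A^{-4}\Lambda^3.$$
So we may replace $f_j$ by $F_j$ with an acceptable error.

Next, let $G(t)=e^{it\Delta}P_{N^2}(\chi y^l(0))$ on $\T^2$. We have
$$(i\partial_t+\Delta)(\chi y^l)=2\nabla\chi\cdot\nabla y^l+(\Delta\chi)y^l,$$
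and the right hand side is $O(AM\delta)$ in $L^2_xL^2_\Omega$. In the same norm, $\nabla(\chi y^l(0))=O(N\delta)$. Therefore
$$\|\chi y^l(t)-G(t)\|_{L^2_xL^2_\Omega}\ls\tau AM\delta+N^{-1}\delta\ls A^{-1}\delta.$$
Bernstein's inequality gives $\|G(t,x)\|_4\ls N^3$, so $\|G(t)\|_{L^2_xL^p_\Omega}\ls\delta$ by \eqref{interpolation}. Hence, by \eqref{Holder torus}, we may also replace $\chi y^l$ by $G$ with an acceptable error.

\smallskip
\noindent\textit{Step 3. The averaged operator.}
Expand $F_1$, $F_2$ and the two copies of $G$ in Fourier series, with frequencies $\xi_1,\xi_2,\eta_1,\eta_2$. Only terms with $\xi_1+\xi_2=\eta_1+\eta_2$ contribute. For these, we put
$$a=\xi_1-\eta_1=\eta_2-\xi_2,\qquad b=\xi_1-\eta_2,$$
so that $|\xi_1|^2+|\xi_2|^2-|\eta_1|^2-|\eta_2|^2=2a\cdot b$. It follows that
\begin{equation}\label{operator reduction}
\Big|\frac1\tau\int_0^\tau\mathcal T(F_1,F_2,G,G)\,dt\Big|\ls\|\mathcal A(\phi)\|_{op}\|G(0)\|_{L^2(\T^2)}^2.
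\end{equation}
Here $\mathcal A(\phi)$ is a matrix indexed by $|\eta_1|,|\eta_2|\le2N^2$ and quadratic in $\phi$, and $\mathcal A(z)$ is the matrix in Lemma \ref{tensor} with
\begin{gather*}
h_{\xi_1\xi_2\eta_1\eta_2}=\mathbf 1_{\xi_1+\xi_2=\eta_1+\eta_2}\,\frac{(\varphi_M-\varphi_{M/2})(\xi_1)}{\la\xi_1\ra}\,\frac{(\varphi_M+\varphi_{M/2})(\xi_2)}{\la\xi_2\ra}\,\beta(a,b)\,\vartheta(-\tau a\cdot b),\\
\beta(a,b)=1-\varphi_K(a)^2-\varphi_K(b)^2.
\end{gather*}

We claim that
\begin{equation}\label{flattening}
[h]^2\le\sum_{\xi_2}\sup_{\eta_2}\sum_{\xi_1,\eta_1}|h_{\xi_1\xi_2\eta_1\eta_2}|^2\ls\Lambda A^{-2}.
\end{equation}
In the splitting $(\xi_1\xi_2\eta_1\,|\,\eta_2)$, each row has at most one non-zero entry. The operator norm is thus the largest norm of a column. In the splitting $(\xi_1\eta_1\,|\,\xi_2\eta_2)$, the matrix is block diagonal in $a$. We bound each block by its Hilbert--Schmidt norm, noting that $a$ and $\xi_2$ determine $\eta_2$. The other two splittings reduce to these, because $h$ is symmetric in $(\eta_1,\eta_2)$. This proves the first inequality.

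For the second one, fix $\xi_2$ and $\eta_2$, and hence $a$. The frequency $\xi_1$ satisfies $M/2\le|\xi_1|\le2M$ and determines $\eta_1$. If $|a|\le K$, then $\beta(a,b)=0$ unless $|b|\le2K$, which leaves $O(K^2)$ values of $\xi_1$. If $|a|>K$, we use \eqref{counting}. In both cases,
$$\sum_{\xi_1,\eta_1}|h_{\xi_1\xi_2\eta_1\eta_2}|^2\ls\frac1{\la\xi_2\ra^2}\Big(\frac{K^2}{M^2}+\frac1M+\frac1{\tau MK}\Big)\ls\frac{A^{-2}}{\la\xi_2\ra^2}.$$
Summing over $|\xi_2|\le2M$, we get \eqref{flattening}.

By \eqref{transfer}, Lemma \ref{tensor} and \eqref{flattening}, we have $\big\|\|\mathcal A(\phi)\|_{op}\big\|_{\Lambda/4}\ls\Lambda^{3/2}A^{-1}$. By Minkowski's inequality, $\big\|\|G(0)\|_{L^2}\big\|_p\ls\delta$. Since $\frac4\Lambda+\frac2p=1$, the expectation of \eqref{operator reduction} is $O(\Lambda^{3/2}A^{-1}\delta^2)$. This is acceptable, and the proof is complete.
\end{proof}

Iterating Theorem \ref{stability} over decreasing frequencies, we obtain uniqueness for all times.

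\begin{cor}[Pathwise uniqueness]\label{uniqueness}
Let $u$ and $v$ be as in Theorem \ref{stability}. If $u(0)=v(0)$ almost surely, then $u=v$ almost surely.
\end{cor}

\begin{proof}
Since $P_{N/2}=P_{N/2}P_N$, the quantity $d_N(t)$ is non-decreasing in $N$. Let $R_j=2^{2^j}$, so that $\log\log R_j\le j$. Suppose that $d_{R_j}(s)\le R_j^{-1/20}$ and $|t-s|\le(80C_1j)^{-1}$. If $j$ exceeds some fixed $j_0$, then Theorem \ref{stability} gives
$$d_{R_{j-1}}(t)\le d_{R_j}(t)\le2C_1R_j^{\frac1{80}-\frac1{20}}\le R_j^{-\frac1{40}}=R_{j-1}^{-\frac1{20}}.$$
We start from $d_{R_J}(0)=0$ and descend from $J$ to any $j\ge j_0$. This shows that
$$d_{R_j}(t)\le R_j^{-\frac1{20}}\qquad\textup{for }|t|\le\frac1{80C_1}\sum_{i=j+1}^J\frac1i.$$
Letting $J\to\infty$, we get this bound for all $t\in\R$. Letting $j\to\infty$ and using monotonicity, we conclude that $d_N(t)=0$ for all $N$ and $t$. The claim follows by homogeneity and continuity in time.
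\end{proof}

\section{Proof of the Main Theorem}

We first turn uniqueness into the existence of a flow. Let $\nu$ be a translation invariant probability measure on $X$ satisfying \eqref{LG}. Denote by $\mathcal P(\nu)$ the set of laws on $C(\R;X)$ of homogeneous random solutions whose value at each time has law $\nu$.

\begin{prop}[From random solutions to a flow]\label{flow}
If $\mathcal P(\nu)$ is not empty, then it has exactly one element, and this element is the image of $\nu$ under a Borel map $\Phi:X\to C(\R;X)$. The map $\Phi$ has the properties $(i)$--$(iii)$ of Theorem \ref{main theorem}, with $\nu$ in place of $\mu$.
\end{prop}

\begin{proof}
Let $\mathbf P,\mathbf P'\in\mathcal P(\nu)$, possibly equal. Disintegrate them with respect to the initial value, as $\mathbf P=\int\mathbf P_f\,d\nu(f)$ and $\mathbf P'=\int\mathbf P'_f\,d\nu(f)$. Let $S_x$ denote translation by $x$. By homogeneity and uniqueness of the disintegration, for each $x$ we have
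$$\mathbf P_{S_xf}=(S_x)_*\mathbf P_f\qquad\textup{for $\nu$-almost every }f,$$
and likewise for $\mathbf P'$. Hence the law $\int\mathbf P_f\otimes\mathbf P'_f\,d\nu(f)$ defines a homogeneous pair of admissible solutions with the same initial data. By Corollary \ref{uniqueness}, it is carried by the diagonal. Therefore $\mathbf P_f$ and $\mathbf P'_f$ are the same Dirac mass for almost every $f$, and we denote its location by $\Phi(f)$.

This proves everything except the group property. If $u$ has law $\mathbf P$, then the law of $u(s+\cdot)$ also belongs to $\mathcal P(\nu)$. Thus $u(s+\cdot)=\Phi(u(s))$ almost surely, that is, $\Phi_{t+s}=\Phi_t\circ\Phi_s$ almost everywhere.
\end{proof}

We can now prove Theorem \ref{main theorem}. We use the following known fact: for each $L$, there is a random solution in $C(\R;H^{-\alpha}(\T_L^2))$ whose law at each time is $\mu_L$. It is contained in \cite{B96}, and a direct proof by compactness, for any compact surface, is given in \cite{OT}. These papers renormalize the equation with the variance on the torus rather than with $\sigma_N$. This changes solutions only by a factor $e^{ic_Lt}$ with $c_L\in\R$, which preserves $\mu_L$. After an independent, uniformly distributed translation, such a solution is homogeneous. Hence Propositions \ref{local} and \ref{flow} apply to $\mu_L$. The resulting map is Bourgain's flow $\Phi^L$, since the latter commutes with translations and preserves $\mu_L$. Let $u^L$ be a random solution whose law is the element $\mathbf P^L$ of $\mathcal P(\mu_L)$.

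\smallskip
\noindent\textit{Tightness.}
By Proposition \ref{local}, the bounds of Lemma \ref{fixed time} hold for $u^L(t)$ uniformly in $L$ and $t$. Together with the equation, they give
$$\|u^L_N(t)-u^L_N(s)\|_q\ls_q(\log N)^{3/2}\min\{1,N^2|t-s|\}.$$
The kernel of $\la\nabla\ra^{-\alpha/2}(P_{2N}-P_N)$ has $L^1$ norm $O(N^{-\alpha/2})$. Let $\tilde X$ be the space with norm $\|\la x\ra^{-2}\la\nabla\ra^{-\alpha/2}f\|_{L^2}$. Summing in $N$ and using Minkowski's inequality, we get, for every $q\ge2$,
$$\big\|\|u^L(0)\|_{\tilde X}\big\|_q\ls_q1,\qquad\big\|\|u^L(t)-u^L(s)\|_{\tilde X}\big\|_q\ls_q|t-s|^{\alpha/8}.$$
The embedding $\tilde X\subset X$ is compact. By Kolmogorov's criterion and the Arzel\`a--Ascoli theorem, the laws $\mathbf P^L$ are tight on $C(\R;X)$. In particular, the measures $\mu_L$ are tight on $X$.

\smallskip
\noindent\textit{Identification of the limit.}
Let $\mathbf P$ be a limit point of $\mathbf P^{L_n}$, and let $u$ have law $\mathbf P$. Then $u$ is homogeneous, and each $u(t)$ has law $\mu$, which satisfies \eqref{LG} by Proposition \ref{local}. By Lemma \ref{fixed time} and Fubini's theorem, almost surely $\cN(u(t))$ exists for almost every $t$ and $\cN(u)\in L^1_{loc}(\R;X^2)$. For $\psi\in C_c^\infty(\R^2)$ and $t\in\R$, the functional
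$$E_N(v)=\la v(t)-v(0),\psi\ra-i\int_0^t\la v(s),\Delta\psi\ra\,ds+i\lambda\int_0^t\la\cN_N(v(s)),\psi\ra\,ds$$
is continuous on $C(\R;X)$. By \eqref{F2}, we have $\E|E_N(u^L)|\ls|t|N^{-1}\log N\,\|\psi\|_*$ uniformly in $L$. By weak convergence, the same bound holds for $u$. We let $N\to\infty$, now using \eqref{F2} for $u$, and take countable dense families of $t$ and $\psi$. It follows that $u$ is almost surely a solution, so $\mathbf P\in\mathcal P(\mu)$.

Proposition \ref{flow} now provides $\Phi$ with the properties $(i)$--$(iii)$. Since $\mathcal P(\mu)$ has only one element, the whole sequence $\mathbf P^{L_n}$ converges weakly to $\mathbf P$.

\smallskip
\noindent\textit{Strong convergence.}
Let $f^n$ and $f$ be as in $(iv)$. The pairs $(\Phi^{L_n}(f^n),\Phi(f))$ are tight. If $(u,v)$ is the limit in law of a subsequence, then $u$ and $v$ both have law $\mathbf P$. Moreover $u(0)=v(0)$ almost surely, because $f^n-f\to0$ in probability. Hence
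$$u=\Phi(u(0))=\Phi(v(0))=v\quad\textup{almost surely}.$$
Note that the pair $(u,v)$ is not required to be homogeneous here. Thus $\Phi^{L_n}(f^n)-\Phi(f)$ tends to zero in law, and therefore in probability, in $C(\R;X)$.

Finally, Skorokhod's representation theorem gives random paths $u^n$ and $u$, with laws $\mathbf P^{L_n}$ and $\mathbf P$, such that $u^n\to u$ almost surely. They satisfy $u^n=\Phi^{L_n}(u^n(0))$ and $u=\Phi(u(0))$ almost surely, so their initial values form the required coupling. This completes the proof of Theorem \ref{main theorem}. \qed

\end{document}
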